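\documentclass[a4paper,12pt,fleqn]{amsart}
\usepackage[T1]{fontenc}
\usepackage[hmargin=19mm,vmargin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\rm(\roman*)}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\mass}{\mathfrak{m}}
\newcommand{\cost}{\mathfrak{c}}
\newcommand{\wt}{\mathfrak{w}}
\newcommand{\Wt}{\mathfrak{M}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\id}{id}

\title{Continuous retractions and manifold structure for spaces of Sobolev mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
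Let $\M$ be a compact manifold, $\N\subset\R^\nu$ a closed submanifold, $0<s\le 1$ and $1\le p<\infty$. We prove that $W^{s,p}(\M,\N)$ is a continuous retract of one of its neighbourhoods in the linear space $W^{s,p}(\M,\R^\nu)$. Nothing is assumed on the topology of $\N$ or on the size of $sp$. It follows that $W^{s,p}(\M,\N)$ is \emph{always a topological Hilbert manifold}, including in the range $sp<\dim\M$, where its elements may have dense sets of topological singularities.

If $1\le sp<\dim\M$ and $\N$ is $(\lfloor sp\rfloor-1)$-connected, then the retraction can be defined on the whole linear space, and $W^{s,p}(\M,\N)$ is homeomorphic to $\ell^2$. This applies to $W^{1,2}(\mathbb{B}^3,\mathbb{S}^2)$.

The proof replaces the generic grids and generic projections of the existing theory by a flow. This flow collapses any sufficiently small set, almost does not increase the Sobolev energy, and depends continuously on the set.
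\end{abstract}

\maketitle

\section{Introduction}

Let $\M$ and $\N$ be smooth Riemannian manifolds. Throughout the paper, we assume that
\begin{gather}
\label{a1}
\N\subset\R^\nu\text{ is compact, connected, without boundary, and }\dim\N\ge 1,\\
\label{a2}
\M\text{ is compact and connected, of dimension }m\ge1\text{, with or without boundary},\\
\label{a3}
0<s\le 1\text{ and }1\le p<\infty.
\end{gather}
The space $W^{s,p}(\M,\R^\nu)$ carries the norm given by $\|u\|_{W^{s,p}}^p:=\|u\|_{L^p}^p+|u|_{W^{s,p}}^p$, where
\[
|u|_{W^{1,p}}^p:=\int_\M|\nabla u|^p,\qquad
|u|_{W^{s,p}}^p:=\int_\M\int_\M\frac{|u(x)-u(y)|^p}{d_\M(x,y)^{m+sp}}\dif x\dif y\quad\text{if }s<1.
\]
The maps with values in $\N$ almost everywhere form a closed subset $W^{s,p}(\M,\N)$, to which we give the induced distance.

When $sp>m$, a map which is close to $W^{s,p}(\M,\N)$ is uniformly close to $\N$, and it can be projected onto $\N$ pointwise. For this reason $W^{s,p}(\M,\N)$ is a Banach manifold \cite{Eells,Palais68}, and linear constructions carry over to it. When $sp=m$, one can still project after a convolution \cite{SU,BN}. When $sp<m$, both procedures fail. This failure is the common source of the approximation, extension, lifting and homotopy problems for Sobolev mappings (see the introduction of \cite{BPVS25}). We address here the underlying \emph{retraction problem}: is there a continuous way of sending the maps which are close to $W^{s,p}(\M,\N)$ back into that space, without moving those which already belong to it? And is $W^{s,p}(\M,\N)$ a manifold in any sense?

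\medskip
Let us review what is available when $sp<m$. There are two substitutes for the pointwise projection. For highly connected targets, Hardt and Lin \cite{HL87} compose with a generic translate of a singular retraction of $\R^\nu$ onto $\N$. For general targets, one restricts the map to the skeleton of a generic grid and extends it homogeneously. The second device is behind the strong density theorems \cite{Bethuel,HangLin,BM15,BPVS15,Detaille}, and generic grids are also used for the extension of traces \cite{VS}. They enter as well in the theorem of Mironescu and Van Schaftingen \cite{MVS} on lifting in compact covering spaces, which completed the analysis of \cite{BBM,BC}. In all these arguments, the generic choice is made for one map at a time. It is not continuous with respect to the map, since a moving singularity may have to cross the skeleton.

The study of $W^{s,p}(\M,\N)$ as a topological space was started by Brezis and Li \cite{BL}. Hang and Lin \cite{HangLin} classified the path components of $W^{1,p}(\M,\N)$ and proved that they are open. The fractional case was studied by Brezis and Mironescu \cite{BM01} and by Bousquet \cite{Bousquet}, and Stern \cite{Stern} estimated the energy of connecting paths. These works deal with paths between two given maps. To our knowledge, the literature does not say whether $W^{s,p}(\M,\N)$ is even locally contractible when $sp<m$.

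Our main result answers the retraction problem for every target.

\begin{theorem}
\label{t1}
Assume \eqref{a1}--\eqref{a3}.\\
Then there exist an open subset $\mathcal U$ of $W^{s,p}(\M,\R^\nu)$ containing $W^{s,p}(\M,\N)$, and a continuous map $\mathcal R:\mathcal U\to W^{s,p}(\M,\N)$, such that $\mathcal R(u)=u$ for every $u\in W^{s,p}(\M,\N)$.
\end{theorem}

Thus $W^{s,p}(\M,\N)$ is an absolute neighbourhood retract. In particular, it is locally contractible and has the homotopy type of a CW complex. Any linear operation which keeps maps close to $W^{s,p}(\M,\N)$ acquires a continuous $\N$-valued counterpart. For instance, $\mathcal R(\sum_i t_iu_i)$ is a barycentre of nearby maps $u_i$, defined on a neighbourhood which does not depend on the number of these maps. This independence is the main difficulty. Interpolating between generic choices costs a multiplicative constant for each parameter, and here the parameters range over an infinite-dimensional space.

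Theorem~\ref{t1} leads to a complete description of the local topology.

\begin{theorem}
\label{t2}
Assume \eqref{a1}--\eqref{a3}.\\
Then $W^{s,p}(\M,\N)$ is homeomorphic to an open subset of the Hilbert space $\ell^2$. Two spaces of this form are homeomorphic if and only if they are homotopy equivalent.
\end{theorem}

For the targets considered by Hardt and Lin, both statements become global.

\begin{theorem}
\label{t3}
Assume \eqref{a1}--\eqref{a3}, $1\le sp<m$, and $\pi_j(\N)=0$ for $1\le j\le\lfloor sp\rfloor-1$. Then
\begin{enumerate}
\item $W^{s,p}(\M,\N)$ is a continuous retract of the whole space $W^{s,p}(\M,\R^\nu)$;
\item $W^{s,p}(\M,\N)$ is homeomorphic to $\ell^2$.
\end{enumerate}
\end{theorem}

Theorem~\ref{t3} covers $W^{1,2}(\M,\N)$ whenever $m\ge3$ and $\N$ is simply connected. It covers \emph{every} target when $1\le sp<2\le m$, which is exactly the range where lifting in compact covering spaces fails \cite{MVS}.

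\medskip
These results rest on the following statement, in which the target plays no role. For $\varepsilon>0$ and $F:\M\to[0,1]$, set
\[
\mass(\varepsilon,F):=\varepsilon^{-sp}\int_\M F .
\]
One should think of $F$ as the indicator function of a union of bad cubes of size $\varepsilon$.

\begin{theorem}
\label{t4}
Assume \eqref{a2}--\eqref{a3} and $\partial\M=\emptyset$. There exist $\varepsilon_0,\mass_0,C>0$ with the following property. Let
\[
\mathcal A:=\{(\varepsilon,F);\ 0<\varepsilon<\varepsilon_0,\ F:\M\to[0,1],\ \Lip F\le1/\varepsilon,\ \mass(\varepsilon,F)<\mass_0\}\subset\R\times C^0(\M).
\]
One can associate with each $(\varepsilon,F)\in\mathcal A$ a measurable map $\Phi=\Phi_{\varepsilon,F}:\M\to\M$ such that
\begin{enumerate}
\item $F\circ\Phi\le1/2$ a.e.;
\item $\int g\circ\Phi\le2\int g$ for every Borel function $g\ge0$, and $\|f\circ\Phi\|_{W^{s,p}}\le C\|f\|_{W^{s,p}}$ for every $f\in W^{s,p}(\M)$;
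\item $(\varepsilon,F,f)\mapsto f\circ\Phi_{\varepsilon,F}$ is continuous from $\mathcal A\times W^{s,p}(\M)$ to $W^{s,p}(\M)$;
\item if $\mass(\varepsilon_n,F_n)\to0$ and $f_n\to f$ in $W^{s,p}$, then $f_n\circ\Phi_{\varepsilon_n,F_n}\to f$ in $W^{s,p}$.
\end{enumerate}
\end{theorem}

The map $\Phi$ does the job of the homogeneous extension from a generic skeleton, and of the thickening of \cite{BPVS15}, but it involves no choice. We obtain it from the vector field $-x|x|^{q-m}$ of the monotonicity formula for harmonic maps \cite{Price}. This field contracts lengths at rate at most $|x|^{q-m}$ and contracts volumes at rate $q|x|^{q-m}$. Its flow therefore does not increase $\int|\nabla f|^q$, by the classical distortion criterion for composition operators \cite{GGR}. The property survives superposition with arbitrary nonnegative weights, so that we may let the bad set attract itself. The work consists in collapsing this set completely, scale after scale, with a total weight of order $\mass(\varepsilon,F)$. For $s<1$, the same computation is made in a weighted half-space, in the spirit of \cite{CS}.

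We do not treat $s>1$, for which we have no substitute for this monotonicity. We also do not claim any regularity of $\mathcal R$ beyond continuity.

\medskip
The plan is as follows. Section~\ref{s2} lists the classical results that we use. Section~\ref{s3}, the core of the paper, contains the proofs of Theorems~\ref{t4} and~\ref{t1}. Theorem~\ref{t2} is proved in Section~\ref{s4} and Theorem~\ref{t3} in Section~\ref{s5}.

\section{About retracts and Sobolev spaces}
\label{s2}

A metric space is an \emph{absolute neighbourhood retract} (ANR) if, whenever it is a closed subset of a metric space, it is a retract of some neighbourhood. A retract of an open subset of a normed space is an ANR. An ANR has the homotopy type of a CW complex. A nonempty ANR in which every continuous image of a sphere $\mathbb S^n$, $n\ge0$, is null-homotopic is contractible, and it is then a retract of every metric space containing it as a closed subset. See \cite{Hu,Palais66} for these facts.

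An \emph{$\ell^2$-manifold} is a separable metrizable space locally homeomorphic to $\ell^2$. Every $\ell^2$-manifold is homeomorphic to an open subset of $\ell^2$ \cite{Henderson}, and homotopy equivalent $\ell^2$-manifolds are homeomorphic \cite{HS}. We will use Toru\'nczyk's criterion.

\begin{proposition}[\cite{Tor}]
\label{tor}
Let $X$ be a separable complete metric ANR. Assume that, for every open cover $\mathcal V$ of $X$ and every sequence of continuous maps $f_n:[0,1]^n\to X$, there exist continuous maps $g_n:[0,1]^n\to X$ such that
\begin{enumerate}
\item for all $n$ and $a\in[0,1]^n$, some element of $\mathcal V$ contains both $f_n(a)$ and $g_n(a)$;
\item each point of $X$ has a neighbourhood meeting at most one of the sets $g_n([0,1]^n)$.
\end{enumerate}
Then $X$ is an $\ell^2$-manifold.
\end{proposition}

From now on we write
\[
E:=W^{s,p}(\M,\R^\nu),\qquad X:=W^{s,p}(\M,\N),
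\]
and $\|\cdot\|$ is the norm of $W^{s,p}$. We fix $\iota>0$ and a map $\Pi\in C_c^\infty(\R^\nu,\R^\nu)$ which retracts $\{\dist(\cdot,\N)\le\iota\}$ onto $\N$. Since $s\le1$, the map $w\mapsto\Pi\circ w$ is continuous on $E$.

If $\partial\M\neq\emptyset$, even reflection is a bounded linear extension operator from $\M$ to its double, again because $s\le1$. It preserves the constraint and is a right inverse of the restriction. Hence Theorem~\ref{t1}, and the contractibility of $X$, pass from the double to $\M$.

Assume now that $\partial\M=\emptyset$. We define a mollifier $S_\varepsilon$ by convolving in finitely many charts with an even nonnegative kernel of radius $A\varepsilon$ and unit mass, and by patching with a partition of unity. The operators $S_\varepsilon$ are uniformly bounded on $L^p$ and on $E$, and $S_\varepsilon w$ takes its values in the closed convex hull of the range of $w$. For $\varepsilon>0$ small, $(\varepsilon,w)\mapsto S_\varepsilon w\in C^1$ is continuous on $L^p$. We fix $A$ so large that, for small $\varepsilon$,
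\begin{equation}
\label{b1}
\Lip S_\varepsilon(\Pi\circ w)\le\frac{\iota}{2\varepsilon},\quad\forall\,w\in E.
\end{equation}
We have $\|S_\varepsilon w-w\|_{L^p}\le C\varepsilon^s\|w\|$, and the left-hand side is $O(\varepsilon^2)$ if $w$ is smooth. By density,
\begin{equation}
\label{b2}
\|S_\varepsilon w-w\|+\varepsilon^{-s}\|S_\varepsilon w-w\|_{L^p}\to0\text{ as }\varepsilon\to0\text{, uniformly on compact subsets of }E.
\end{equation}

Finally, for $0<\sigma<1$ and $U\in C_c^\infty(\M\times[0,\infty))$, let
\[
\mathcal E_\sigma(U):=\int_0^\infty\int_\M\rho^{p-\sigma p-1}|\nabla U(x,\rho)|^p\dif x\dif\rho<\infty .
\]
By the theory of weighted traces (see \cite{MR}),
\begin{equation}
\label{b3}
\|U(\cdot,0)\|_{W^{\sigma,p}}^p\le C_\sigma\bigl(\mathcal E_\sigma(U)+\|U(\cdot,0)\|_{L^p}^p\bigr),
\end{equation}
and every $f\in C^\infty(\M)$ has such an extension $U$ with $\mathcal E_\sigma(U)\le C_\sigma\|f\|^p_{W^{\sigma,p}}$.

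\section{Retraction}
\label{s3}

In this section, $\partial\M=\emptyset$ and $\M$ is isometrically embedded in a Euclidean space. We denote its metric by $\mathsf g$ and its geodesic balls by $B(x,r)$.

When $sp\ge m$, Theorem~\ref{t4} holds with $\Phi=\id$. Indeed, if $F(x)>1/2$, then $F\ge1/4$ on $B(x,\varepsilon/4)$, so that $\mass(\varepsilon,F)$ is bounded from below. In Sections~\ref{s31}--\ref{s34}, we therefore assume that
\[
\kappa:=sp<m .
\]
We fix $q_*\in(\kappa,m)$, with $q_*<p$ if $s<1$. Unless stated otherwise, constants depend only on $\M$, $s$, $p$ and $q_*$.

\subsection{The basic ingredient}
\label{s31}
Let $y\in\M$, $0<h\le1$ and $\kappa\le q\le q_*$. At the point $(x,\rho)\in\M\times\R$, we set
\[
\alpha:=m-q,\quad d:=(|x-y|^2+\rho^2)^{1/2},\quad z:=(d^2+h^2)^{1/2},\quad G_y:=h\,z^{-\alpha-1},
\]
where $|x-y|$ is the Euclidean distance. We identify $\M$ with $\M\times\{0\}$.

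\begin{lemma}
\label{l1}
There exist a vector field $Z_y$ and a function $I_y\ge0$ on $\M\times\R$, depending smoothly on $(x,\rho,y,h,q)$, and constants $C_1,c_1>0$, with the following properties. The field $Z_y$ is supported in a fixed compact set and restricts to a tangent field $\xi_y$ on $\M$. Moreover, with $Z_y^\rho$ its last component,
\begin{gather}
\label{c1}
\langle\nabla_eZ_y,e\rangle\ge-I_y|e|^2\text{ for every tangent vector }e,\\
\label{c2}
\dv\xi_y+qI_y\le C_1-c_1G_y\text{ on }\M,\\
\label{c3}
\dv Z_y+pI_y+(p-\sigma p-1)Z_y^\rho/\rho\le C_1\text{ if }\rho>0\text{ and }0<\sigma p\le q,\\
\label{c4}
|Z_y|+|\nabla Z_y|\le C_1z^{-\alpha},\qquad h|\nabla I_y|+h|\nabla G_y|\le C_1G_y .
\end{gather}
\end{lemma}

\begin{proof}
Let $\psi:=d^2/2$. Then $|\nabla\psi|\le d$. The component of $x-y$ normal to $\M$ at $x$ is $O(|x-y|^2)$, and thus $|\nabla^2\psi-\id|\le C_0d^2$. Set $L:=(p+2m+1)C_0$, and choose $z_0>0$ with $4Lz_0^2\le m-q_*$. Let $\theta\in C_c^\infty(\R)$ be nonnegative and equal to $e^{Lz^2}$ on $[0,z_0]$. We define
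\[
\omega(z):=(z+h)^{-\alpha}\theta(z),\qquad Z_y:=-\omega(z)\nabla\psi,\qquad I_y:=\omega(z)(1+C_0d^2)+C',
\]
with $C'$ a large constant. Estimate \eqref{c4} follows by differentiation, and $Z_y^\rho=-\omega\rho$. Where $z\ge z_0$, the quantities $\nabla Z_y$, $\omega(1+C_0d^2)$ and $G_y$ are uniformly bounded. Hence \eqref{c1}--\eqref{c3} hold there if $C'$, and then $C_1$, are large.

Assume that $z\le z_0$. We have
\[
\nabla Z_y=-\omega\nabla^2\psi-\frac{\omega'}{z}\nabla\psi\otimes\nabla\psi,\qquad
-\frac{\omega'}{\omega}=\frac{\alpha}{z+h}-2Lz\ge0 ,
\]
whence \eqref{c1}. Since $d^2=(z-h)(z+h)$, the trace of the second term of $\nabla Z_y$ is at most
\[
-\omega'd^2/z=\omega\,(\alpha-\alpha h/z-2Ld^2).
\]
Recalling that $\alpha+q=m$, we find on $\M$ that
\[
\dv\xi_y+qI_y\le\omega\bigl((m+q)C_0d^2-2Ld^2-\alpha h/z\bigr)+qC' .
\]
This gives \eqref{c2}, because $\omega\ge(2z)^{-\alpha}$. Similarly, the left-hand side of \eqref{c3} is at most
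\[
\omega\bigl(\sigma p-q+(p+m+1)C_0d^2-2Ld^2\bigr)+pC'\le pC'.\qedhere
\]
\end{proof}

\subsection{The estimates for composition}
\label{s32}
Let $\gamma\ge0$. On a bounded interval $[t_0,t_1]$, consider piecewise constant functions $h(t)\in(0,1]$ and $q(t)\in[\kappa+\gamma,q_*]$, and a piecewise weakly continuous family of finite nonnegative measures $\mu_t$ on $\M$. Using the parameters $h(t)$ and $q(t)$, we set
\begin{equation}
\label{d1}
(Z_t,\xi_t,I_t,G_t):=\int_\M(Z_y,\xi_y,I_y,G_y)\dif\mu_t(y).
\end{equation}
Then \eqref{c1} and the second estimate in \eqref{c4} hold unchanged, while \eqref{c2} and \eqref{c3} hold with $C_1$ replaced by $C_1\mu_t(\M)$. Let $\Phi$ be the \emph{inverse} of the flow of $\xi_t$ from time $t_0$ to time $t_1$. We denote by $\mathcal D(\gamma,\cost)$ the set of diffeomorphisms $\Phi$ obtained in this way with $\int_{t_0}^{t_1}\mu_t(\M)\dif t\le\cost$.

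\begin{lemma}
\label{l2}
Let $\cost\le1$ and $\Phi\in\mathcal D(\gamma,\cost)$.
\begin{enumerate}
\item We have $\int g\circ\Phi\le e^{C_1\cost}\int g$ for $g\ge0$, and $\|f\circ\Phi\|\le C\|f\|$ for $f\in W^{s,p}(\M)$.
\item If $f$ is smooth, then $f\circ\Phi$ is bounded, in terms of $f$ and $\gamma$ only, in $W^{1,p+\gamma}$ when $s=1$, and in $W^{s+\gamma/p,p}$ when $s<1$.
\item There exists $a:\M\to[0,\infty)$ with $\int a\le C\cost$ such that, where $a\le1$, and for smooth $f$,
\[
|\Phi(x)-x|\le a(x),\qquad|\nabla(f\circ\Phi)-(\nabla f)\circ\Phi|\le Ca\,|\nabla f|\circ\Phi .
\]
Here gradients are seen as vectors of the ambient space.
\item As $\cost\to0$, we have $\sup\{\|f\circ\Phi-f\|;\ \Phi\in\mathcal D(0,\cost)\}\to0$, uniformly for $f$ in a compact subset of $W^{s,p}(\M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi:=\Phi^{-1}$. Integrating along the trajectories and using \eqref{c1}, we have
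\[
\det D\phi=\exp\int\dv\xi_t\dif t,\qquad|(D\phi)^{-1}|\le\exp\int I_t\dif t ,
\]
where $|\cdot|$ is the operator norm. By \eqref{c2}, it follows that $|(D\phi)^{-1}|^b\det D\phi\le e^{C_1\cost}$ for $0\le b\le\kappa+\gamma$. Changing variables, we obtain the first estimate in (i), and
\begin{equation}
\label{d2}
\int|\nabla(f\circ\Phi)|^b\le e^{C_1\cost}\int|\nabla f|^b,\quad\forall\,b\in(0,\kappa+\gamma].
\end{equation}
This proves (i) and (ii) when $s=1$.

When $s<1$, let $\Psi$ be the inverse of the flow of $Z_t$. It preserves $\M\times[0,\infty)$ and extends $\Phi$. Along a trajectory, the logarithmic derivative of $\rho$ is $Z_t^\rho/\rho$. The same change of variables and \eqref{c3} therefore yield
\begin{equation}
\label{d3}
\mathcal E_\sigma(U\circ\Psi)\le e^{C_1\cost}\mathcal E_\sigma(U),\quad\forall\,\sigma\in[s,s+\gamma/p].
\end{equation}
In view of \eqref{b3} and of the density of smooth functions, this proves (i) and (ii).

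For (iii), we integrate along backward trajectories, as in \cite{CDL}. Let $x(t)$ be the trajectory with $x(t_1)=x$, so that $x(t_0)=\Phi(x)$, and set
\[
a(x):=\int_{t_0}^{t_1}(|\xi_t|+|\nabla\xi_t|)(x(t))\dif t .
\]
The map $x\mapsto x(t)$ belongs to $\mathcal D(\gamma,\cost)$. By (i), \eqref{c4} and the inequality $\alpha\le m-\kappa<m$, we get $\int a\le C\cost$. Clearly $|\Phi(x)-x|\le a(x)$. Let $v(t)$ be the gradient at $x(t)$ of the function $f$ transported by the flow up to time $t$. Then $|v'|\le C(|\xi_t|+|\nabla\xi_t|)|v|$, and Gronwall's lemma gives (iii).

By (i), it suffices to prove (iv) for a single smooth $f$. Let $\Phi_n\in\mathcal D(0,\cost_n)$ with $\cost_n\to0$. By (iii), we have $f\circ\Phi_n\to f$ in $L^p$ and $\nabla(f\circ\Phi_n)\to\nabla f$ in measure. We now use the following standard fact: a sequence which converges in measure, and whose $L^p$ norms have upper limit at most the norm of the limit, converges in $L^p$. If $s=1$, we conclude by \eqref{d2}. If $s<1$, then $\Psi_n\to\id$ in $C^1_{\rm loc}(\{\rho>0\})$ by \eqref{c4}. Hence, for a fixed extension $U$ of $f$, \eqref{d3} implies that $\mathcal E_s(U\circ\Psi_n-U)\to0$, and we conclude by \eqref{b3}.
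\end{proof}

\subsection{The collapsing flow}
\label{s33}
Let $0<\varepsilon<\varepsilon_0$, and let $F:\M\to[0,1]$ satisfy $\Lip F\le1/\varepsilon$. For $j=0,1,2,\dots$, we set
\[
\gamma:=\frac1{\log(1/\varepsilon)},\qquad h_j:=2^{-j}\varepsilon,\qquad q_j:=\kappa+\gamma+\frac{\gamma}{j+1}.
\]
We take $\varepsilon_0<1$ so small that $q_0\le q_*$. The excess of $q_j$ over $\kappa$ will provide compactness, and it is harmless because $\varepsilon^{-\gamma}=e$. We also fix the constants
\[
c_2:=\frac{c_1}{2m},\quad C_2:=\frac{C_1(1+c_2)}{c_2},\quad\delta:=\min\Bigl\{\frac18,\frac{\log2}{C_2}\Bigr\},\quad\delta_j:=2^{-j-2}\delta,
\]
and the thresholds $\tau_0:=1/4$, $\tau_{j+1}:=\tau_j+2\delta_j$. Note that $\tau_j<1/2$. Let $\chi_j,\beta:\R\to[0,1]$ be smooth, with
\begin{gather*}
\chi_j=0\text{ on }(-\infty,\tau_j],\qquad\chi_j=1\text{ on }[\tau_j+\delta_j,\infty),\\
\beta=0\text{ on }(-\infty,1/32],\qquad\beta=1\text{ on }[1/16,\infty).
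\end{gather*}
Let $\vartheta:[0,1]\to[0,1/2]$ be smooth, concave and nondecreasing, with $\vartheta(t)=t$ on $[0,1/4]$. Finally, $\Lambda$ is a large constant, chosen in the proof of Lemma~\ref{l4}.

We construct, for $t\ge0$, diffeomorphisms $\phi_t$ of $\M$ and smooth functions $r_t:\M\to(0,\infty)$. The number $r_t(y)$ represents the current size of the cube which was initially located at $y$. We start from $\phi_0:=\id$ and $r_0:=\varepsilon$. On $[j,j+1)$, we solve
\begin{equation}
\label{e1}
\partial_t\phi_t=\xi_t\circ\phi_t,\qquad
\partial_t\log r_t=-I_t\circ\phi_t-c_2\frac{r_t}{h_j}\,G_t\circ\phi_t .
\end{equation}
Here $\xi_t,I_t,G_t$ are given by \eqref{d1}, with $h=h_j$, $q=q_j$, and with the push-forward measure
\begin{equation}
\label{e2}
\mu_t:=\Lambda\,\delta_j^{-m}h_j^{-q_j}\,(\phi_t)_\#\bigl(\chi_j(F)\,\beta(r_t/h_j)\dif y\bigr).
\end{equation}
At time $j+1$, we continue $\phi_t$ by continuity and we lower $r_t$:
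\begin{equation}
\label{e3}
r_{j+1}:=h_j\,\vartheta\bigl(r_{(j+1)^-}/h_j\bigr).
\end{equation}
Thus $r_t$ is nonincreasing in $t$, $r_t\le h_j$ on $[j,j+1)$, and $r_{j+1}\ge r_{(j+1)^-}/4$.

Extend the kernels smoothly to the ambient space. Then \eqref{e1}--\eqref{e2} is an ordinary differential equation for $(\phi_t,\log r_t)$ in a Banach space of continuous maps on $\M$. Its right-hand side is locally Lipschitz, is continuous in $(\varepsilon,F)\in\R\times C^0(\M)$, and is bounded as long as $r_t\le h_j$. The solution therefore exists on the whole interval and depends continuously on $(\varepsilon,F)$. The fields \eqref{d1} are smooth in $x$, and $\xi_t$ is tangent to $\M$. Consequently, $\phi_t$ is a diffeomorphism of $\M$, $r_t$ is smooth, and
\begin{equation}
\label{e4}
(\varepsilon,F,t)\mapsto\phi_t^{-1}\text{ is continuous with values in }C^1(\M,\M).
\end{equation}

We consider the metric $\mathsf g_t:=r_t^{-2}\phi_t^*\mathsf g$ on $\M$, with distance $d_t$ and balls $B_t(y,\cdot)$.

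\begin{lemma}
\label{l3}
The metric $\mathsf g_t$ is nondecreasing in $t$, and $F$ is $1$-Lipschitz for $d_t$. If $y\in\M$ and $0<\eta\le\delta$, then $r_t(y)/2\le r_t\le2r_t(y)$ on $B_t(y,\eta)$, and
\begin{equation}
\label{e5}
B\bigl(\phi_t(y),\eta\,r_t(y)/2\bigr)\subset\phi_t\bigl(B_t(y,\eta)\bigr)\subset B\bigl(\phi_t(y),2\eta\,r_t(y)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{c1} and \eqref{e1}, we have $\partial_t\log|D\phi_t\,e|\ge-I_t\circ\phi_t\ge\partial_t\log r_t$ for every tangent vector $e\ne0$. Since \eqref{e3} lowers $r_t$, the metric is nondecreasing. As $F$ is $1$-Lipschitz for $\mathsf g_0=\varepsilon^{-2}\mathsf g$, it remains so for $\mathsf g_t$.

Let $\ell_t$ be the differential of $\log r_t$, and let $|\cdot|_t$ be the norm induced by $\mathsf g_t$ on covectors. This norm is nonincreasing in $t$. On $[j,j+1)$,
\[
\partial_t\ell_t=-\mathrm d(I_t\circ\phi_t)-c_2\frac{r_t}{h_j}\bigl((G_t\circ\phi_t)\,\ell_t+\mathrm d(G_t\circ\phi_t)\bigr).
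\]
By \eqref{c4}, both $|\mathrm d(I_t\circ\phi_t)|_t$ and $|\mathrm d(G_t\circ\phi_t)|_t$ are at most $C_1(r_t/h_j)\,G_t\circ\phi_t$. Since $r_t\le h_j$, we obtain, wherever $\ell_t\neq0$,
\[
\partial_t|\ell_t|_t\le\frac{r_t}{h_j}\,(G_t\circ\phi_t)\,\bigl(C_1+c_2C_1-c_2|\ell_t|_t\bigr).
\]
The operation \eqref{e3} does not increase $|\ell_t|_t$, because $0\le t\vartheta'(t)\le\vartheta(t)$. Since $\ell_0=0$, it follows that $|\ell_t|_t\le C_2$ for all $t$. By the choice of $\delta$, the function $r_t$ stays within a factor $2$ of $r_t(y)$ on $B_t(y,\delta)$. Comparing the lengths of curves which start from $y$ and stay in this ball, we obtain \eqref{e5}.
\end{proof}

The next lemma is the key estimate. We set
\[
\cost(t):=\int_0^t\mu_{t'}(\M)\dif t',\qquad\lambda_j:=2^{-j(q_j-q_{j+1})}\le1 .
\]

\begin{lemma}
\label{l4}
If $\Lambda$ is large and $\mass_0$ is small, then every $(\varepsilon,F)\in\mathcal A$ satisfies $\cost(\infty)\le1$, $e^{C_1\cost(\infty)}\le2$ and, for every $j\ge0$,
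\begin{gather}
\label{f1}
\cost(\infty)-\cost(j)\le C\,\mass(\varepsilon,F)\prod_{i<j}\lambda_i,\\
\label{f2}
|\{F\circ\phi_j^{-1}>1/2\}|\le C\,h_j^\kappa\,\mass(\varepsilon,F).
\end{gather}
\end{lemma}

\begin{proof}
We work on the maximal time interval on which $e^{C_1\cost(t)}\le2$. There, $J_t:=\det D\phi_t\le2$ by \eqref{c2}. For $t\in[j,j+1)$, let
\begin{gather*}
V_t:=\{y\in\M;\ d_t(y,y')<\delta\text{ for some }y'\text{ with }F(y')>\tau_j\},\\
\wt_t:=\mathbf 1_{V_t}\,e^{-C_1\cost(t)}\,r_t^{-q_j}J_t,\qquad\Wt_t:=\int_\M\wt_t .
\end{gather*}
By Lemma~\ref{l3}, the sets $V_t$ decrease with $t$, and $V_0\subset\{F>1/8\}$. Since $\varepsilon^{-q_0}=e^2\varepsilon^{-\kappa}$, we have
\begin{equation}
\label{f3}
\Wt_0\le8e^2\,\mass(\varepsilon,F).
\end{equation}

\smallskip\noindent
\emph{Step 1. The decrease of $\Wt_t$ controls $\cost(t)$.} Let $t\in[j,j+1)$, $h:=h_j$ and $q:=q_j$. By \eqref{e1}, \eqref{c2} and the choice of $c_2$,
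\begin{equation}
\label{f4}
\partial_t\log\bigl(e^{-C_1\cost(t)}r_t^{-q}J_t\bigr)\le(-c_1+qc_2)\,G_t\circ\phi_t\le-\frac{c_1}2\,G_t\circ\phi_t .
\end{equation}
Since $V_t$ decreases, $\wt_t$ is nonincreasing on $[j,j+1)$, and
\[
\Wt_t\le\Wt_j-\frac{c_1}2\int_j^t\int_\M(G_{t'}\circ\phi_{t'})\,\wt_{t'}\dif y\dif t' .
\]
The measure $\mu_t$ is carried by points $x'=\phi_t(y')$ with $F(y')>\tau_j$ and $r_t(y')>h/32$. For such a point, \eqref{e5} shows that $\phi_t(V_t)\supset B(x',\delta h/64)$. On this ball, $G_{x'}\ge c\,h^{q-m}$. Using $r_t\le h$ and Fubini's theorem, we find that
\[
\int_\M(G_t\circ\phi_t)\,\wt_t\ge\frac{h^{-q}}2\int_{\phi_t(V_t)}G_t\ge c\,\mu_t(\M).
\]
Hence there is a constant $c_3>0$, independent of $\Lambda$, such that
\begin{equation}
\label{f5}
\Wt_t\le\Wt_j-c_3\bigl(\cost(t)-\cost(j)\bigr),\quad\forall\,t\in[j,j+1).
\end{equation}

\smallskip\noindent
\emph{Step 2. Passing to the next scale.} We claim that
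\begin{equation}
\label{f6}
\wt_{j+1}\le\frac{\lambda_j}2\bigl(\wt_j+\wt_{(j+1)^-}\bigr)\text{ on }\M .
\end{equation}
It suffices to consider $y\in V_{j+1}$. Since $r_{j+1}\le2^{-j}$, we have $r_{j+1}^{-q_{j+1}}\le\lambda_jr_{j+1}^{-q}$. If $r_{(j+1)^-}(y)\le h/4$, then \eqref{e3} does not modify $r$ at $y$. Thus $\wt_{j+1}(y)\le\lambda_j\wt_{(j+1)^-}(y)$, and \eqref{f6} follows because $\wt_{(j+1)^-}\le\wt_j$.

Otherwise, $r_t(y)>h/4$ for \emph{every} $t\in[j,j+1)$. Choose $y'$ with $F(y')>\tau_{j+1}$ and $d_{j+1}(y,y')<\delta$. For every $t\in[j,j+1)$, Lemma~\ref{l3} gives $d_t(y,y')<\delta$ and $r_t(y')>h/8$. It also gives
\[
r_t>h/16\quad\text{and}\quad F>\tau_j+\delta_j\quad\text{on }B_t(y',\delta_j).
\]
Therefore $\chi_j(F)\beta(r_t/h)=1$ on this ball. By \eqref{e5}, its image under $\phi_t$ contains $B(\phi_t(y'),\delta_jh/16)$ and is contained in $B(\phi_t(y),h)$. As $J_t\le2$, the ball $B_t(y',\delta_j)$ has volume at least $c(\delta_jh)^m$ for the original metric $\mathsf g$. By \eqref{e2}, we get $\mu_t(B(\phi_t(y),h))\ge c\Lambda h^{m-q}$, and thus $G_t(\phi_t(y))\ge c\Lambda$. Inserting this into \eqref{f4}, and recalling that $r_{j+1}\ge r_{(j+1)^-}/4$, we obtain
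\[
\wt_{j+1}(y)\le\lambda_j\,4^m e^{-c\Lambda}\,\wt_j(y).
\]
We choose $\Lambda$ such that $4^me^{-c\Lambda}\le1/2$. This proves \eqref{f6}.

\smallskip\noindent
\emph{Step 3. Conclusion.} Combining \eqref{f5} and \eqref{f6}, we have
\begin{equation}
\label{f7}
\Wt_{j+1}\le\lambda_j\Bigl(\Wt_j-\frac{c_3}2\bigl(\cost(j+1)-\cost(j)\bigr)\Bigr).
\end{equation}
By \eqref{f3}, \eqref{f5} and \eqref{f7}, we have $\cost(t)\le2\Wt_0/c_3\le C\mass_0$ on our time interval. If $\mass_0$ is small, it follows by continuity that this interval is $[0,\infty)$, and also that $\cost(\infty)\le1$. Then \eqref{f7} yields $\cost(\infty)-\cost(j)\le2\Wt_j/c_3$ and $\Wt_j\le\Wt_0\prod_{i<j}\lambda_i$, whence \eqref{f1}. Finally, $\{F>1/2\}\subset V_j$, and so
\[
|\{F\circ\phi_j^{-1}>1/2\}|\le\int_{V_j}J_j\le2h_j^{q_j}\Wt_j\le2h_j^\kappa\Wt_0 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{t4}}
\label{s34}
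For $t\le T$, let $\Phi_{t,T}:=\phi_t\circ\phi_T^{-1}$, so that $\Phi_{0,T}=\Phi_{0,t}\circ\Phi_{t,T}$. Let $\mathcal K\subset\mathcal A$ be compact, and let $\gamma_0>0$ be the minimum of $\gamma$ on $\mathcal K$. We have
\[
\sum_jj(q_j-q_{j+1})=\gamma\sum_j\frac{j}{(j+1)(j+2)}=\infty .
\]
Hence, by \eqref{f1}, there exist numbers $\cost_t\le1$ with $\cost_t\to0$ as $t\to\infty$, and such that
\begin{equation}
\label{g1}
\Phi_{t,T}\in\mathcal D(\gamma_0,\cost_t),\quad\forall\,T\ge t,\ \forall\,(\varepsilon,F)\in\mathcal K .
\end{equation}
Fix a smooth function $f$, and set $f_T:=f\circ\Phi_{0,T}$.

\smallskip\noindent
\emph{Step 1. The family $\{f_T;\ T\ge0,\ (\varepsilon,F)\in\mathcal K\}$ is relatively compact in $W^{s,p}$.} If $s<1$, this follows from Lemma~\ref{l2}(ii) and the compact embedding $W^{s+\gamma_0/p,p}\hookrightarrow W^{s,p}$.

If $s=1$, the family is bounded in $W^{1,p+\gamma_0}$. By the theorems of Rellich and Vitali, it suffices to show that the gradients form a totally bounded set for the convergence in measure. Fix $t$. By \eqref{e4}, the gradients $\nabla f_T$ with $T\le t$ form a compact subset of $C^0$. The maps $\Phi_{t,T}$ with $T\ge t$ are bounded in $W^{1,p}$, by Lemma~\ref{l2}(i) applied to the coordinate functions, and so they are relatively compact in $L^p$. It follows that the family
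\[
\{(\nabla f_t)\circ\Phi_{t,T};\ T\ge t,\ (\varepsilon,F)\in\mathcal K\}
\]
is relatively compact in measure. It is also bounded in $L^p$, independently of $t$, by Lemma~\ref{l2}(i). By Lemma~\ref{l2}(iii) and \eqref{g1}, the difference $\nabla f_T-(\nabla f_t)\circ\Phi_{t,T}$ tends to $0$ in measure as $t\to\infty$, uniformly in $T\ge t$ and on $\mathcal K$. This gives the total boundedness.

\smallskip\noindent
\emph{Step 2. Passing to the limit.} We have $f_T=f_t\circ\Phi_{t,T}$. By Step 1, \eqref{g1} and Lemma~\ref{l2}(iv), the functions $f_T$ converge in $W^{s,p}$ as $T\to\infty$, uniformly on $\mathcal K$. By \eqref{e4}, the limit is continuous on $\mathcal K$. Since $\mathcal K$ is arbitrary, it is continuous on $\mathcal A$.

Applying this to the coordinate functions, we see that $\Phi_{0,T}$ converges in measure to a map $\Phi:\M\to\M$. The limit of $f_T$ is then $f\circ\Phi$. Item (i) of the theorem follows from \eqref{f2}. By Lemmas~\ref{l2}(i) and~\ref{l4}, the two estimates in (ii) hold for smooth functions. The first one then holds for all Borel functions, and the second one extends to $W^{s,p}$ by density. Item (iii) follows from (ii) and from the continuity just proved for smooth $f$. Finally, \eqref{f1} shows that $\Phi_{0,T}\in\mathcal D(0,C\mass(\varepsilon,F))$ for all $T$. Item (iv) is therefore a consequence of Lemma~\ref{l2}(iv). \qed

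\subsection{Proof of Theorem~\ref{t1}}
\label{s35}
Here $sp$ is again arbitrary. We decrease $\varepsilon_0$, if necessary, so that $S_\varepsilon$ is defined and \eqref{b1} holds for $\varepsilon<\varepsilon_0$. For $w\in E$ and $0<\varepsilon<\varepsilon_0$, let
\[
v_{w,\varepsilon}:=S_\varepsilon(\Pi\circ w),\qquad
F_{w,\varepsilon}:=\min\Bigl\{1,\Bigl(\frac2\iota\dist(v_{w,\varepsilon},\N)-1\Bigr)_+\Bigr\}.
\]
By \eqref{b1}, we have $\Lip F_{w,\varepsilon}\le1/\varepsilon$. The set $\mathcal O$ of pairs $(w,\varepsilon)$ such that $\mass(\varepsilon,F_{w,\varepsilon})<\mass_0$ is open. For such a pair, let $\Phi:=\Phi_{\varepsilon,F_{w,\varepsilon}}$. By Theorem~\ref{t4}(i),
\begin{equation}
\label{h1}
\dist(v_{w,\varepsilon}\circ\Phi,\N)\le3\iota/4\quad\text{a.e.}
\end{equation}
Hence
\[
\mathcal P(w,\varepsilon):=\Pi\circ v_{w,\varepsilon}\circ\Phi
\]
belongs to $X$. The map $\mathcal P:\mathcal O\to X$ is continuous by Theorem~\ref{t4}(iii).

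\begin{lemma}
\label{l5}
Assume that $w_n\to u\in X$ in $E$, that $\varepsilon_n\to0$, and that $\dist(w_n,X)\le\varepsilon_n^2$.\\
Then $(w_n,\varepsilon_n)\in\mathcal O$ for large $n$, and $\mathcal P(w_n,\varepsilon_n)\to u$.
\end{lemma}

\begin{proof}
Choose $u_n\in X$ with $\|w_n-u_n\|\le2\varepsilon_n^2$, so that $u_n\to u$. Write $v_n:=v_{w_n,\varepsilon_n}$ and $F_n:=F_{w_n,\varepsilon_n}$. Where $F_n>0$, we have $|v_n-u_n|>\iota/2$. By Chebyshev's inequality and \eqref{b2},
\[
\int F_n\le C\|S_{\varepsilon_n}(\Pi\circ w_n-u_n)\|_{L^p}^p+C\|S_{\varepsilon_n}u_n-u_n\|_{L^p}^p=O(\varepsilon_n^{2p})+o(\varepsilon_n^{sp}).
\]
Thus $\mass(\varepsilon_n,F_n)\to0$. Moreover, $v_n\to u$ in $E$, by \eqref{b2}. Theorem~\ref{t4}(iv) shows that $v_n\circ\Phi_{\varepsilon_n,F_n}\to u$ in $E$, and it remains to compose with $\Pi$.
\end{proof}

For $w\in E\setminus X$, set $\varepsilon(w):=\dist(w,X)^{1/2}>0$. We define
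\[
\mathcal U:=X\cup\{w\in E\setminus X;\ (w,\varepsilon(w))\in\mathcal O\},\qquad
\mathcal R(w):=\begin{cases}w,&\text{if }w\in X\\ \mathcal P(w,\varepsilon(w)),&\text{if }w\in\mathcal U\setminus X.\end{cases}
\]
The set $\mathcal U\setminus X$ is open and $\mathcal R$ is continuous on it. By Lemma~\ref{l5}, every point of $X$ is interior to $\mathcal U$ and is a point of continuity of $\mathcal R$. This proves Theorem~\ref{t1} when $\partial\M=\emptyset$. The general case follows by doubling, as explained in Section~\ref{s2}. \qed

\section{Manifold structure}
\label{s4}

In this section, we prove Theorem~\ref{t2}. The space $X$ is separable and complete, and it is an ANR by Theorem~\ref{t1}. In order to apply Proposition~\ref{tor}, we push compact sets apart by means of fast oscillations.

\begin{lemma}
\label{l6}
There exists $c>0$ with the following property. Let $\delta:X\to(0,1]$ be continuous, and let $K,K'\subset X$ be compact.\\
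Then there is a continuous map $g:K\to X$ such that
\[
\|g(u)-u\|\le\delta(u)\quad\text{and}\quad\|g(u)-v\|\ge c\,\delta(u),\qquad\forall\,u\in K,\ \forall\,v\in K'.
\]
\end{lemma}

\begin{proof}
In an interior chart of $\M$, fix $\eta\in C_c^\infty$ with $\int\eta^2\dif x=1$. For $\lambda\ge1$ and $v\in E$, set
\[
\psi_\lambda(x):=\eta(x)\,(\sin\lambda x_1,\sin2\lambda x_1,\dots,\sin\nu\lambda x_1),\qquad
L_\lambda(v):=\lambda^s\int\langle v,\psi_\lambda\rangle\dif x .
\]
We have $\|\lambda^{-s}\psi_\lambda\|\le C$. Translating each component by half a period, we see that $|L_\lambda(v)|\le C\|v\|$. Since $L_\lambda(v)\to0$ as $\lambda\to\infty$ when $v$ is smooth, this convergence is uniform on compact subsets of $E$.

Let $0<b\le1$ and $g_\lambda(u):=\Pi\circ(u+b\,\delta(u)\lambda^{-s}\psi_\lambda)$. For large $\lambda$, this defines a continuous map from $K$ to $X$. The function $H(y,e):=\Pi(y+e)-\Pi(y)$ satisfies $|\partial_eH|\le C$ and $|\partial_yH|\le C|e|$. Hence
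\[
\|g_\lambda(u)-u\|\le Cb\,\delta(u)\,(1+\lambda^{-s}\|u\|).
\]
We fix $b$, independent of $K$, $K'$ and $\delta$, so that the right-hand side is at most $\delta(u)$ on $K$ for large $\lambda$. By Taylor's formula,
\[
L_\lambda(g_\lambda(u))=L_\lambda(u)+b\,\delta(u)\int\langle D\Pi(u)\psi_\lambda,\psi_\lambda\rangle\dif x+O(\lambda^{-s}).
\]
For $y\in\N$, the matrix $D\Pi(y)$ is a projection onto $T_y\N$, and so its trace is $\dim\N$. By the Riemann--Lebesgue lemma, the integral tends to $(\dim\N)/2\ge1/2$, uniformly on $K$. For large $\lambda$, we thus have $L_\lambda(g_\lambda(u)-v)\ge b\,\delta(u)/4$ on $K\times K'$, and we take $g:=g_\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
Let $\mathcal V$ and $(f_n)$ be as in Proposition~\ref{tor}. The function
\[
\delta(u):=\frac14\sup_{V\in\mathcal V}\min\{1,\dist(u,X\setminus V)\}
\]
is positive and $1/4$-Lipschitz. The ball of $X$ with centre $u$ and radius $2\delta(u)$ is contained in an element of $\mathcal V$. We define inductively $g_n:=g\circ f_n$, where $g$ is given by Lemma~\ref{l6} with $K:=f_n([0,1]^n)$ and $K':=\bigcup_{i<n}g_i([0,1]^i)$. Then condition (i) of Proposition~\ref{tor} holds.

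Let $u\in X$. If $\|g_n(a)-u\|<\delta(u)$, then $\|f_n(a)-u\|\le\delta(f_n(a))+\delta(u)$, and thus $\delta(f_n(a))\ge3\delta(u)/5$. The point $g_n(a)$ is then at distance at least $3c\,\delta(u)/5$ from the images of all the $g_i$ with $i<n$. Therefore the ball with centre $u$ and radius $\min\{1,c/4\}\,\delta(u)$ meets at most one image, which is condition (ii).

Hence $X$ is an $\ell^2$-manifold. The two assertions of the theorem now follow from the results of \cite{Henderson,HS} recalled in Section~\ref{s2}.
\end{proof}

\section{Global retraction}
\label{s5}

In this section, we prove Theorem~\ref{t3}. Let $k:=\lfloor sp\rfloor$, so that $1\le k\le m-1$. By Theorems~\ref{t1} and~\ref{t2} and the facts in Section~\ref{s2}, it suffices to show that every continuous map $f:\mathbb S^n\to X$, $n\ge0$, is null-homotopic. We may assume that $\partial\M=\emptyset$.

\subsection{The singular retraction}
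Let $K_0$ be the convex hull of $\N\cup\{0\}$, and let $Q$ be an open cube containing $K_0$. We use the following result of Hardt and Lin \cite{HL87}, in the smooth form given in \cite[Section 2]{BPVS13}. Since $\N$ is $(k-1)$-connected, there exist a closed set $\Sigma$, disjoint from $\N$ and contained in finitely many affine subspaces of codimension $k+1$, and a smooth retraction $\varpi:Q\setminus\Sigma\to\N$, such that
\[
|D\varpi|\le C/\dist(\cdot,\Sigma).
\]
We choose $\iota$ and $\Pi$ in Section~\ref{s2} so that $\Pi=\varpi$ on $\{\dist(\cdot,\N)\le\iota\}$, and so that $Q$ contains the closed $\iota$-neighbourhood of $K_0$.

The next lemma makes a whole compact family transverse to $\Sigma$ by means of a single perturbation. The idea is that of Thurston's jiggling lemma \cite{Thurston}.

\begin{lemma}
\label{l7}
Let $\mathcal W\subset C^1(\M,\R^\nu)$ be a compact set of maps with values in $K_0$.\\
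Then there exists a Lipschitz map $\zeta:\M\to\R^\nu$, with $|\zeta|\le\iota/4$, such that $w\mapsto\varpi\circ(w+\zeta)$ is continuous from $\mathcal W$ to $X$.
\end{lemma}

\begin{proof}
There are finitely many orthogonal projections $P_i:\R^\nu\to\R^{k+1}$ and points $b_i$ such that $\dist(y,\Sigma)\ge\min_i|P_iy-b_i|$ for all $y$. Since $m\ge k+1$, we can find a linear map $A:\R^m\to\R^\nu$ such that every $P_iA$ is onto. Fix a smooth triangulation of $\M$. Let $\zeta_0:\M\to\R^m$ be affine on each simplex and send the vertices to points in general position. Then $\zeta_0$ provides coordinates on each $m$-simplex. In these coordinates, the maps $w\in\mathcal W$ have a common Lipschitz constant $L_0$. We set
\[
\zeta:=A\bigl(\dist(L\zeta_0^1,b\mathbb Z),\dots,\dist(L\zeta_0^m,b\mathbb Z)\bigr),
\]
with $b>0$ so small that $|\zeta|\le\iota/4$.

The manifold $\M$ is a finite union of pieces on each of which $\zeta$ is affine in these coordinates, with linear part $LA\operatorname{diag}(\pm1)$. For each $i$, some $k+1$ columns of $P_iA$ form an invertible matrix. If $L$ is large compared with $L_0$, then on each piece the map $P_i(w+\zeta)$ expands distances in the corresponding $k+1$ variables, when the other variables are fixed. By Fubini's theorem,
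\[
|\{\dist(w+\zeta,\Sigma)<t\}|\le Ct^{k+1},\quad\forall\,t>0,\ \forall\,w\in\mathcal W .
\]
For the same reason, the closed set $(w+\zeta)^{-1}(\Sigma)$ lies in finitely many Lipschitz graphs of dimension $m-k-1\le m-2$. Consequently, the maps $\varpi\circ(w+\zeta)$ are bounded in $W^{1,q}$ for every $q\in[1,k+1)$. If $w_n\to w$ in $\mathcal W$, the corresponding maps and their gradients converge a.e. By Vitali's theorem, they converge in $W^{1,q}$ for every such $q$.

This proves the lemma when $s=1$. When $s<1$, choose $q$ with $sp<q<\min\{p,k+1\}$, so that $q>1$. The Gagliardo--Nirenberg inequality \cite{BMgn}
\[
\|g\|_{W^{q/p,p}}\le C\|g\|_{L^\infty}^{1-q/p}\|g\|_{W^{1,q}}^{q/p}
\]
gives the convergence in $W^{q/p,p}$, and hence in $W^{s,p}$.
\end{proof}

\subsection{Proof of Theorem~\ref{t3}}
Let $f:\mathbb S^n\to X$ be continuous. By Lemma~\ref{l5} and compactness, there exists $\varepsilon>0$ such that $(f(a),t)\in\mathcal O$ for all $a\in\mathbb S^n$ and $0<t\le\varepsilon$. By the same lemma, $(a,t)\mapsto\mathcal P(f(a),t)$ extends continuously by $f(a)$ at $t=0$. Thus $f$ is homotopic to $a\mapsto\mathcal P(f(a),\varepsilon)$.

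Write $v_a:=v_{f(a),\varepsilon}$ and $F_a:=F_{f(a),\varepsilon}$. Let $\zeta$ be given by Lemma~\ref{l7} for the family $\mathcal W:=\{tv_a;\ a\in\mathbb S^n,\ 0\le t\le1\}$. We perform successively the following homotopies, with $t$ running from $0$ to $1$:
\begin{gather*}
(a,t)\mapsto\Pi\circ(v_a+t\zeta)\circ\Phi_{\varepsilon,F_a},\\
(a,t)\mapsto\varpi\circ(v_a+\zeta)\circ\Phi_{\varepsilon,(1-t)F_a},\\
(a,t)\mapsto\varpi\circ\bigl((1-t)v_a+\zeta\bigr).
\end{gather*}
The first one starts from $\mathcal P(f(a),\varepsilon)$. By \eqref{h1}, it takes its values in $X$ and ends where the second one starts. The second one takes its values in $X$ by Theorem~\ref{t4}(ii). It ends where the third one starts, because $\Phi_{\varepsilon,0}=\id$ by Theorem~\ref{t4}(iv). All three are continuous, by Theorem~\ref{t4}(iii) and Lemma~\ref{l7}. The last one ends at the map $\varpi\circ\zeta$, which does not depend on $a$. Hence $f$ is null-homotopic. \qed

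\end{document}
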